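\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\def\M{\mathcal M}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Ad{\mathop{\rm Ad}}
\def\vt{\mathbin{\overline{\otimes}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\title{\textbf{\textsc{Outer Actions of $p$-adic Groups}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the $p$-adic Lie groups all of whose outer actions on factors
are strictly outer: they are exactly those whose closed abelian normal
subgroups are discrete. We also show that outer actions of semisimple groups
over non-archimedean local fields of any characteristic are strictly outer.
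No assumption is made on the factor. As applications, every non-trivial
action of $PSL_n(\Q_p)$ on a separable II$_1$ factor is strictly outer, and
$SL_n(\Z_p)$ has exactly one outer action on the hyperfinite II$_1$ factor,
up to conjugacy.
\end{abstract}

\section*{Introduction}

We study the problem of deciding for which locally compact groups an outer
action on a factor is automatically strictly outer. We solve it for $p$-adic
Lie groups and for semisimple groups over non-archimedean local fields.

\smallskip

Let $\alpha$ be a continuous action of a locally compact group $G$ on a
factor $M$. The action is \emph{outer} if $\alpha_g$ is not inner for any
$g \neq e$, and it is \emph{strictly outer} \cite{[V2]} if
$$M' \cap (M \rtimes G) = \C.$$
The second condition implies the first, and for discrete groups they are
equivalent by Fourier expansion. In general they differ, and it is the second
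one that is needed in applications. It makes $M \rtimes H$ a factor for every
closed subgroup $H$. For compact groups it is equivalent to minimality
\cite{[V1]}, which is the hypothesis of the uniqueness theorem of T. Masuda
and R. Tomatsu \cite{[MT]}.

Several sufficient conditions are known. S. Vaes \cite{[V2]} treated infinite
tensor product actions. R. Boutonnet and A. Brothier \cite{[BB]} gave a
criterion for totally disconnected groups, in which a compact open subgroup
is assumed to act minimally. A. Marrakchi and S. Vaes \cite{[MV]} proved that
outer actions on full factors are strictly outer. B. Morando \cite{[Mo]}
proved that an action on a type II factor is strictly outer if no $\alpha_g$,
$g \neq e$, is approximately inner. These last two theorems rest on spectral
gap. They do not apply to the hyperfinite II$_1$ factor $R$, all of whose
automorphisms are approximately inner. We know of no earlier example of a
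non-discrete totally disconnected group for which the two notions agree on
all factors.

\medskip

Our hypotheses concern only the group. When $G$ is totally disconnected, the
relative commutant $M' \cap (M \rtimes G)$ is carried by a closed normal
subgroup $S$, the support of the action. Near the identity it is approximated
by bundles of twisted group algebras of finite groups. In a twisted group
algebra a homogeneous unitary is defined only up to a phase, but the
commutator of two of them is canonical. We show, when $S$ has a finitely
generated open pro-$p$ subgroup, that these commutators converge, and that
their limits implement inner automorphisms of $M$ (Theorem 2.4). It follows
that the support of an outer action is abelian (Theorem 2.5).

\medskip

The support is defined in Section 1, and the two theorems above are proved in
Section 2. The remaining sections apply them to three families of groups.

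\noindent
$\bullet$ $p$-adic Lie groups. All the outer actions of such a group are
strictly outer if and only if all its closed abelian normal subgroups are
discrete (Theorem 3.2).

\noindent
$\bullet$ Semisimple groups over non-archimedean local fields of any
characteristic. All their outer actions are strictly outer (Theorem 4.2). For
groups such as $PSL_n(k)$, so is every non-trivial action on a separable
II$_1$ factor (Corollary 4.3).

\noindent
$\bullet$ Just infinite pro-$p$ groups and certain simple groups
(Proposition 5.1). For the compact groups in our three families we get an
analogue of V. Jones' theorem \cite{[J]} on the uniqueness of outer actions
of a finite group on $R$ (Corollary 5.3).

\medskip

\noindent
\textbf{Notations and conventions}.
The letter $G$ denotes a second countable, totally disconnected, locally
compact group. Its compact open subgroups form a basis of neighbourhoods of
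$e$. Actions are continuous, and $[g,h] = ghg^{-1}h^{-1}$. For a profinite
group $P$, finite generation is meant topologically, $P'$ is the closed
commutator subgroup and $\Phi(P)$ is the Frattini subgroup. A closed subgroup
$L$ with $L\Phi(P) = P$ is equal to $P$. A pro-$p$ group is finitely
generated if and only if its Frattini subgroup is open. We refer to
\cite{[DDMS]} for these facts, and to \cite{[NT],[T]} for crossed products.

\section{The support and its first properties}

We fix an action $\alpha$ of $G$ on a factor $M$. The crossed product
$\M = M \rtimes G$ is generated by $M$ and unitaries $\lambda_g$ with
$\lambda_g x \lambda_g^* = \alpha_g(x)$. We put $N = M' \cap \M$. The group
$G$ acts on $N$ by $\beta_g = \Ad \lambda_g$.

Let $\delta : \M \longrightarrow \M \vt L(G)$ be the dual coaction, given by
$\delta(x\lambda_g) = x\lambda_g \otimes \lambda_g$. Its fixed point algebra
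is $M$ \cite{[NT]}. If $C \subset G$ is compact and open, its characteristic
function $1_C$ belongs to the Fourier algebra $L(G)_*$. Thus
$E_C = ({\rm id} \otimes 1_C) \circ \delta$ is a normal $M$-bimodule map with
$$E_C(x \lambda_g) = 1_C(g)\, x\lambda_g, \quad x \in M, \ g \in G.$$
It is an idempotent whose range $\M_C$ is the ultraweakly closed span of the
spaces $M\lambda_g$, $g \in C$. The map $C \longmapsto E_C$ is finitely
additive. The maps $E_C$ separate the points of $\M$, since the functions
$1_C$ span a dense subspace of $L(G)_*$. Being bimodule maps, they preserve
$N$. We put $N_C = N \cap \M_C = E_C(N)$. Then
$$N_C N_D \subset N_{CD}, \quad (N_C)^* = N_{C^{-1}}, \quad
\beta_g(N_C) = N_{gCg^{-1}}.$$
If $K$ is a compact open subgroup, $N_K$ is a von Neumann algebra. If
$a \in N_{gK}$, then $|a| \in N_K$, and the partial isometry
$\lim_{\varepsilon \to 0} a(\varepsilon + |a|)^{-1}$ in the polar
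decomposition of $a$ belongs to $N_{gK}$.

Supports of elements of crossed products are a classical tool, see
\cite{[NT],[BB]}, and the idea of confining $N$ to a subgroup appears in
\cite{[Mo]}. In our setting the definition takes the following form.

\begin{defi}
The support of $\alpha$ is the set $S$ of elements $g \in G$ such that
$N_C \neq 0$ for every compact open neighbourhood $C$ of $g$.
\end{defi}

Inner automorphisms will always be detected by the next standard lemma.

\begin{lemm}
Let $g \in G$, and let $a \neq 0$ belong to $N_C$ for every compact open
neighbourhood $C$ of $g$. Then $\alpha_g$ is inner. If $g = e$, then $a$ is a
scalar.
\end{lemm}

\noindent
\textbf{Proof}. Put $y = \lambda_g^* a$. For every compact open subgroup $K$
we have $y \in \M_K$, so $\delta(y) \in \M \vt L(K)$. An element of
$\bigcap_K L(K)$ commutes with $\ell^\infty(K \backslash G)$ for all $K$,
hence with $L^\infty(G)$, and so it lies in $L^\infty(G) \cap L(G) = \C$.
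Thus $\delta(y) = y_0 \otimes 1$ for some $y_0$, and $y_0 = E_K(y) = y$.
Hence $y \in M$. Since $a$ commutes with $M$, we have
$yx = \alpha_g^{-1}(x)y$ for all $x \in M$. As $M$ is a factor, $y$ is a
multiple of a unitary, and it is a scalar if $g = e$. $\square$

\begin{prop}
Let $C \subset G$ be compact and open.

\noindent
1) We have $N_C \neq 0$ if and only if $C \cap S \neq \emptyset$.

\noindent
2) If $N_C \neq 0$ and $b \in \M$ satisfies $N_C\, b = 0$, then $b = 0$.

\noindent
3) The support $S$ is a closed normal subgroup of $G$.

\noindent
4) If $\alpha$ is outer and $S$ is discrete, then $\alpha$ is strictly outer.
\end{prop}

\noindent
\textbf{Proof}. 1) If $C \cap S = \emptyset$, then by compactness $C$ has a
finite partition into compact open sets $C_i$ with $N_{C_i} = 0$, and hence
$N_C = 0$. The converse is the definition.

2) Let $r(C)$ be the supremum of the right supports of the elements of $N_C$.
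For every sufficiently small compact open subgroup $K$, the set $C$ is a
finite disjoint union of cosets $g_iK$. Then $N_C = \sum_i N_{g_iK}$, so
$r(C) = \bigvee_i r(g_iK)$. We have $a^*a \in N_K$ for $a \in N_{g_iK}$, and
therefore $r(C) \in N_K$. By Lemma 1.2 the non-zero projection $r(C)$ is a
scalar. So $r(C) = 1$, which is the assertion.

3) It is clear that $S$ is closed, contains $e$, and is stable under
inversion and conjugation. Let $g,h \in S$ and let $W$ be a compact open
neighbourhood of $gh$. Choose compact open neighbourhoods $C$ of $g$ and $D$
of $h$ with $CD \subset W$. By 2) we have $0 \neq N_CN_D \subset N_W$. Hence
$gh \in S$.

4) Let $g \in S$, and choose $C$ with $C \cap S = \{g\}$. By 1) we have
$N_C = N_D$ for every compact open set $D$ with $g \in D \subset C$. Lemma
1.2 shows that $\alpha_g$ is inner. Thus $S = \{e\}$, and the same lemma
gives $N_K = \C$ for every compact open subgroup $K$. Now let $a \in N$ and
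put $b = a - E_K(a)$. For every compact open set $C$ we have
$E_C(b) = E_{C \setminus K}(a) = 0$ by 1). So $a = E_K(a)$ is a scalar.
$\square$

\begin{lemm}
Let $K$ be a compact open subgroup, and let $b \in N$ be fixed by $\beta_t$
for all $t \in S \cap K$. Then $b$ commutes with $N_K$.
\end{lemm}

\noindent
\textbf{Proof}. Let $L$ be an open normal subgroup of $K$, and let
$b_L = \int_L \beta_u(b)\,du$, for the normalized Haar measure. This element
is fixed by $L$. It is also fixed by $S \cap K$, since this subgroup is
normal in $K$. Hence $b_L$ commutes with $\M_{(S \cap K)L}$, which contains
$N_K$ by Proposition 1.3. Finally $b_L$ tends ultraweakly to $b$ as $L$
decreases to $\{e\}$. $\square$

\section{Supports and commutators}

We keep the notations of Section 1. Throughout this section we assume that
$G$ has a compact open subgroup $U$ which is a \emph{finite direct product of
pro-$p$ groups}, for possibly different primes $p$. We put $P = S \cap U$.
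Every closed subgroup of $U$ is again such a product, so its Frattini
subgroup is open when it is finitely generated.

The finite quotients of $U$ are nilpotent. We can therefore fix a chain
$U = U_0 \supset U_1 \supset \cdots$ of open normal subgroups of $U$, with
trivial intersection, such that each index $[U_n : U_{n+1}]$ is a prime
or $1$. For $g \in U$, we put
$$A_n = \{a \in N_U \ | \ \beta_u(a) = a \ {\rm for \ all} \ u \in U_n\},
\quad A_n(g) = A_n \cap N_{gU_n}, \quad Z_n = A_n(e).$$
The von Neumann algebras $A_n$ increase, and averaging over $U_n$ shows that
their union is ultraweakly dense in $N_U$. The map $E_{gU_n}$ commutes with
$\beta_u$ for $u \in U_n$. Hence $A_n$ is graded by the finite group $U/U_n$,
with components $A_n(g)$. The elements of $A_n$ commute with $\M_{U_n}$. So
$Z_n$ is central in $A_n$, and more generally
\begin{equation}
ab = \beta_g(b)a, \quad a \in \M_{gU_n} = \lambda_g\M_{U_n}, \ b \in A_n.
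\end{equation}

Our first lemma says that $A_n$ is a bundle of twisted group algebras over
the spectrum of $Z_n$. For an action of a finite group this is the familiar
description of the relative commutant, see \cite{[J]}.

\begin{lemm}
1) For $g \in U$ there exist a projection $z_n(g) \in Z_n$ and a partial
isometry $v_n(g) \in A_n(g)$ such that
$$v_n(g)^*v_n(g) = v_n(g)v_n(g)^* = z_n(g), \quad A_n(g) = Z_nv_n(g).$$
The projection $z_n(g)$ depends only on $gU_n$, and we have $z_n(e) = 1$,
$z_n(g^{-1}) = z_n(g)$ and $z_n(g)z_n(h) \leq z_n(gh)$.

\noindent
2) The algebra $B_n = A_{n+1} \cap N_{U_n}$ is commutative, commutes with
$A_n$, and contains $Z_n$ and $Z_{n+1}$.
\end{lemm}

\noindent
\textbf{Proof}. 1) Let $a \in A_n(g)$. The elements $a^*a$ and $aa^*$ lie in
$Z_n$ and so are central in $A_n$. Hence
$(a^*a)^2 = (a^*a)(aa^*) = (aa^*)^2$, and $a$ is normal. Take a maximal
family of non-zero partial isometries in $A_n(g)$ with pairwise orthogonal
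supports. Let $v_n(g)$ be its sum and let $z_n(g)$ be the support of
$v_n(g)$. By maximality and polar decomposition, $A_n(g)(1-z_n(g)) = 0$. Thus
$a = (av_n(g)^*)v_n(g)$ for all $a \in A_n(g)$, and $z_n(g)$ is the supremum
of the supports of the elements of $A_n(g)$. The remaining assertions follow,
since $v_n(g)v_n(h) \in A_n(gh)$ has support $z_n(g)z_n(h)$.

2) We have $B_n \subset \M_{U_n}$, so $B_n$ commutes with $A_n$. It clearly
contains $Z_n$ and $Z_{n+1}$. If $U_n = U_{n+1}$, then $B_n = Z_n$ is
commutative. Otherwise let $t \in U_n$ generate $U_n/U_{n+1}$, which has
prime order $p$. For $0 < i < p$, each of $t$ and $t^i$ is a power of the
other modulo $U_{n+1}$. So $z_{n+1}(t^i) = z_{n+1}(t)$, and
$A_{n+1}(t^i) = Z_{n+1}v_{n+1}(t)^i$. Therefore
$B_n = \sum_{i=0}^{p-1} Z_{n+1}v_{n+1}(t)^i$ is commutative. $\square$

\bigskip

For $g,h \in U$, we put
$$c_n(g,h) = v_n(g)v_n(h)v_n(g)^*v_n(h)^* \in A_n([g,h]).$$
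This is a normal partial isometry with support $z_n(g)z_n(h)$. Two
consecutive commutators agree wherever both are defined:

\begin{lemm}
Let $q = z_n(g)z_n(h)z_{n+1}(g)z_{n+1}(h)$. Then
$c_{n+1}(g,h)q = c_n(g,h)q$.
\end{lemm}

\noindent
\textbf{Proof}. The projection $q$ lies in $B_n$, so it commutes with $B_n$
and with $A_n$. The elements $b = v_{n+1}(g)v_n(g)^*$ and
$b' = v_n(g)^*v_{n+1}(g)$ belong to $B_n$, and
$$v_{n+1}(g)q = b\,v_n(g)q, \quad qv_{n+1}(g) = qv_n(g)\,b'.$$
Both right-hand sides commute with $q$. So both left-hand sides are equal to
$qv_{n+1}(g)q$, and $q$ commutes with $v_{n+1}(g)$. It follows that
$u_g = qv_n(g)$ and $w_g = qv_{n+1}(g)$ are unitaries of $qNq$, and that
$w_g = b_gu_g$ for a unitary $b_g$ of $qB_n$. In the same way
$w_h = b_hu_h$. By Lemma 2.1, $b_g$ and $b_h$ commute with each other and
with $u_g$ and $u_h$. Hence $w_gw_hw_g^*w_h^* = u_gu_hu_g^*u_h^*$. $\square$

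\bigskip

To pass to the limit, we need the projections $z_n(g)$ to be large for all
large $n$ simultaneously. This is where finite generation is used.

\begin{lemm}
Let $D$ be one of the groups $P$ and $P'$, and assume that $D$ is finitely
generated. There exist an integer $m$ and projections $f_n \in Z_n$,
$n \geq m$, which increase to $1$ and satisfy $f_n \leq z_n(g)$ for all
$g \in D$.
\end{lemm}

\noindent
\textbf{Proof}. Choose $m$ such that $D \cap U_m \subset \Phi(D)$. For
$s \in P$ and $n \geq m$, we put
$$r_n(s) = \bigvee_{g \in sU_m} z_n(g) \in Z_n.$$
This is the supremum of the right supports of the elements of
$A_n \cap N_{sU_m}$. These spaces increase with $n$. Their union is
ultraweakly dense in $N_{sU_m}$, since averaging over $U_n$ preserves
$N_{sU_m}$. By parts 1) and 2) of Proposition 1.3, $r_n(s)$ increases to $1$.
Now $r_n(s)$ depends only on $sU_m$, and there are finitely many such cosets.
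So the projections $f_n = \bigwedge_{s \in P} r_n(s)$ increase to $1$.

Fix $n \geq m$. The projections $z_n(g)$, $g \in U$, generate a finite
Boolean algebra, which contains $f_n$. Let $y \leq f_n$ be one of its atoms,
and put
$$H = \{g \in U \ | \ y \leq z_n(g)\}.$$
We have to show that $D \subset H$. By Lemma 2.1, $H$ is a subgroup
containing $U_n$. If $g \in H$, then $N_{gU_n} \neq 0$, so $H \subset PU_n$.
Thus $H = LU_n$, where $L = H \cap P$. Since $y \leq f_n$, the group $H$
meets $sU_m$ for every $s \in P$. Hence $L$ and $P$ have the same image in
$U/U_m$, and so do $L'$ and $P'$.

Put $L_0 = L$ in the case $D = P$, and $L_0 = L'$ in the case $D = P'$. Then
$L_0$ is a closed subgroup of $D$ with $L_0(D \cap U_m) = D$. Therefore
$L_0\Phi(D) = D$, and $D = L_0 \subset H$. $\square$

\begin{theo}
Let $D$ be one of the groups $P$ and $P'$, and assume that $D$ is finitely
generated. Then $\alpha_{[g,h]}$ is inner for all $g,h \in D$.
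\end{theo}

\noindent
\textbf{Proof}. We use the projections $f_n$ of Lemma 2.3. If
$j \geq n \geq m$, then $f_n \leq f_j \leq z_j(g)z_j(h)$. Lemma 2.2 thus
gives $c_j(g,h)f_n = c_n(g,h)f_n$. Since $f_n$ increases to $1$, the bounded
sequence $c_j(g,h)$ converges strongly to an element $c(g,h)$, and
\begin{equation}
c(g,h)f_n = c_n(g,h)f_n, \quad n \geq m.
\end{equation}
This element is isometric on the range of each $f_n$, so it is non-zero. It
belongs to $N_{[g,h]U_n}$ for every $n$, because $c_j(g,h)$ does for
$j \geq n$. We conclude by Lemma 1.2. $\square$

\bigskip

For outer actions, this local statement has a global consequence.

\begin{theo}
Assume that $\alpha$ is outer and that $S \cap U$ is finitely generated. Then
$S$ is abelian.
\end{theo}

\noindent
\textbf{Proof}. \emph{Step 1. There is an open subgroup $V \subset U$ such
that $N_V$ is commutative and $S \cap V$ acts trivially on $N_V$.}

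We apply Theorem 2.4 and its proof with $D = P$. The group $P$ is abelian,
and by Lemma 1.2 the elements $c(g,h)$, $g,h \in P$, are scalars. Choose
$n_0 \geq m$ with $f_{n_0} \neq 0$, and put $V = U_{n_0}$. Let
$t \in S \cap V$ and $h \in P$. Then $v_{n_0}(t)$ is a central unitary of
$A_{n_0}$, so (2) gives $c(t,h) = 1$. Using (2) again, we see that
$f_nv_n(t)$ commutes with $v_n(h)$ for all $n \geq m$. The algebra $A_n$ is
the sum of the spaces $Z_nv_n(h)$, $h \in P$, so $f_nv_n(t)$ is central in
$A_n$. By (1) we get $(\beta_t(b) - b)f_n = 0$ for $b \in A_n$. Fixing $b$
and letting $n$ tend to infinity, we find that $\beta_t$ is trivial on
$\bigcup_n A_n$, hence on $N_U$. By Lemma 1.4, $N_V$ is commutative.

\smallskip

Let $g \in S$. We say that a compact open subgroup $K$ is \emph{small for
$g$} if $K$, $gKg^{-1}$ and $g^{-1}Kg$ are contained in $V$.

\smallskip

\noindent
\emph{Step 2. If $K$ is small for $g$, then $N_{gK}$ contains a unitary $v$,
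and hence $N_{gK} = vN_K$.}

Take a maximal family of non-zero partial isometries $v_i \in N_{gK}$ with
pairwise orthogonal initial projections. Since $N_K$ is commutative, we have
$v_i^*v_j = (v_i^*v_i)(v_i^*v_j)(v_j^*v_j) = 0$ for $i \neq j$. So
$v = \sum_i v_i$ is a partial isometry in $N_{gK}$. By maximality
$N_{gK}(1 - v^*v) = 0$, and Proposition 1.3 gives $v^*v = 1$. For
$a \in N_{gK}$, the elements $av^*$ and $vv^*$ lie in the commutative algebra
$N_{gKg^{-1}}$. So $(1 - vv^*)av^* = av^*(1 - vv^*) = 0$, and hence
$(1-vv^*)a = 0$. This means that $N_{Kg^{-1}}(1 - vv^*) = 0$, and therefore
$vv^* = 1$.

\smallskip

\noindent
\emph{Step 3. For every sufficiently small compact open subgroup $L$, the
space $N_{gL}$ commutes with $N_L$.}

Let $K$ and $v$ be as in Step 2. For $t \in S \cap K$, the unitary
$x_t = v^*\beta_t(v)$ belongs to $N_{Kg^{-1}tgKt^{-1}} \subset N_V$. Let
$L \subset K$ be an open subgroup and let $v' \in N_{gL}$ be a unitary. Then
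$v' = vb$ for a unitary $b \in N_K$, and by Step 1
$$v'^*\beta_t(v') = b^*x_tb = x_t.$$
So $x_t \in N_{Lg^{-1}tgLt^{-1}}$ for all $L$. By Lemma 1.2 and outerness,
$g^{-1}tgt^{-1} = e$ and $x_t$ is a scalar. Then $t \longmapsto x_t$ is a
continuous character of the profinite group $S \cap K$, so its kernel is
open. Thus $S \cap L$ fixes $v$ for every sufficiently small $L$, and $v$
commutes with $N_L$ by Lemma 1.4. Since $N_K$ is commutative, all of
$N_{gL} \subset vN_K$ commutes with $N_L$.

\smallskip

\noindent
\emph{Step 4. Conclusion.}

Let $g,h \in S$. Choose $K$ small for $g$ and $h$, and such that $N_{gK}$ and
$N_{hK}$ commute with $N_K$. Let $v \in N_{gK}$ and $w \in N_{hK}$ be
unitaries. Their commutator $c = vwv^*w^*$ does not change when $v$ and $w$
are multiplied by unitaries of $N_K$. By Step 2 we may thus compute it with
$v \in N_{gL}$ and $w \in N_{hL}$, for any open subgroup $L \subset K$. Hence
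$c \in N_C$ for every compact open neighbourhood $C$ of $[g,h]$. By Lemma
1.2, $\alpha_{[g,h]}$ is inner, and so $[g,h] = e$. $\square$

\section{Outer actions of $p$-adic Lie groups}

We begin by showing that a non-discrete closed abelian normal subgroup is
always an obstruction. No Lie structure is needed for this.

\begin{prop}
Assume that $G$ has a non-discrete closed abelian normal subgroup $A$. Then
$G$ has an outer action on an injective factor which is not strictly outer.
\end{prop}

\noindent
\textbf{Proof}. By \cite{[V2]} there is a strictly outer action of $G$ on
$R$. Let $\theta$ be its tensor product with $\Ad \rho$, acting on
$Q = R \vt B(L^2(G))$, where $\rho$ is the right regular representation. We
have $Q^G = R \rtimes G$, and $R \subset R \rtimes G \subset Q$ is a basic
construction \cite{[NT],[V1]}. Hence $(Q^G)' \cap Q$ is anti-isomorphic to
$R' \cap (R \rtimes G)$, and so it is equal to $\C$.

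Let $\Gamma$ be the Pontryagin dual of $A$, which is not compact. The group
$G/A$ acts on it by $(g \cdot \gamma)(a) = \gamma(g^{-1}ag)$. Choose a Borel
map $\kappa : G \longrightarrow A$ with $\kappa(ga) = \kappa(g)a$, and put
$u_\gamma = \gamma \circ \kappa \in L^\infty(G) \subset Q$. This is a
continuous unitary representation of $\Gamma$, and
$\theta_a(u_\gamma) = \gamma(a)u_\gamma$ for $a \in A$. Consequently
$u_\gamma$ normalizes $Q^A$, and
$\theta_g(u_\gamma) \in Q^Au_{g \cdot \gamma}$ for $g \in G$.

Let $\Omega$ be the Gaussian probability space associated with the regular
representation of $\Gamma \rtimes (G/A)$, and let $\sigma$ be the
corresponding representation on $L^2(\Omega)$. The action of $\Gamma$ on
$\Omega$ is mixing, so its eigenfunctions are constant. Let
$M \subset B(L^2(\Omega)) \vt Q$ be the von Neumann algebra generated by
$$M_0 = L^\infty(\Omega) \vt Q^A \quad {\rm and} \quad
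w_\gamma = \sigma_\gamma \otimes u_\gamma, \ \gamma \in \Gamma.$$
The automorphisms $\alpha_g = \Ad \sigma_{gA} \otimes \theta_g$ preserve $M$
and define an action of $G$.

Let $g \in G$, and let $x \in M$ be a non-zero element with
$xy = \alpha_g(y)x$ for all $y \in M$. Taking $y \in 1 \otimes Q^G$, we get
$x = x_0 \otimes 1$ for some $x_0 \in B(L^2(\Omega))$. Taking
$y \in 1 \otimes L^\infty(G/A)$, we get $g \in A$. Taking
$y \in L^\infty(\Omega) \otimes 1$, we then get $x_0 \in L^\infty(\Omega)$.
Finally $y = w_\gamma$ gives $x_0\sigma_\gamma = \gamma(g)\sigma_\gamma x_0$.
So $x_0$ is an eigenfunction, hence a constant, and $\gamma(g) = 1$ for all
$\gamma$. Thus $g = e$ and $x$ is a scalar. This proves that $M$ is a factor
and that $\alpha$ is outer.

For $a \in A$, the automorphism $\alpha_a$ fixes $M_0$ pointwise, and
$\alpha_a(w_\gamma) = \gamma(a)w_\gamma$. By Landstad's characterization of
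crossed products (\cite{[T]}, Chapter X), $M = M^A \rtimes \Gamma$ and the
restriction of $\alpha$ to $A$ is the dual action. The unitaries $w_\gamma$
normalize $M_0$, and the subalgebra $M_0 \rtimes \Gamma$ is all of $M$. So
$M^A = M_0$. By Takesaki duality,
$M \rtimes A \cong M_0 \vt B(L^2(\Gamma))$. This algebra has a non-trivial
centre, which is contained in $M' \cap (M \rtimes G)$. Hence $\alpha$ is not
strictly outer. Since $A$ and $\Gamma$ are amenable, $Q^A$ and
$M = M_0 \rtimes \Gamma$ are injective. $\square$

\bigskip

Together with Theorem 2.5, this settles our problem for $p$-adic Lie groups.

\begin{theo}
Let $G$ be a $p$-adic Lie group. The following assertions are equivalent.

\noindent
1) Every outer action of $G$ on a factor is strictly outer.

\noindent
2) Every outer action of $G$ on an injective factor is strictly outer.

\noindent
3) Every closed abelian normal subgroup of $G$ is discrete.
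\end{theo}

\noindent
\textbf{Proof}. Clearly 1) implies 2), and 2) implies 3) by Proposition 3.1.
Assume 3), and let $S$ be the support of an outer action. By Lazard's theory,
$G$ has an open pro-$p$ subgroup $U$ all of whose closed subgroups are
finitely generated \cite{[DDMS]}. By Theorem 2.5 the closed normal subgroup
$S$ is abelian. So it is discrete, and the action is strictly outer by
Proposition 1.3. $\square$

\begin{coro}
Let $G$ be a $p$-adic Lie group with Lie algebra $\mathfrak g$. If
$\mathfrak g$ is semisimple, every outer action of $G$ on a factor is
strictly outer. The converse holds when $G$ is compact.
\end{coro}

\noindent
\textbf{Proof}. A closed abelian normal subgroup is a $p$-adic Lie group
whose Lie algebra is an abelian ideal of $\mathfrak g$. So it is discrete if
$\mathfrak g$ is semisimple. Now assume that $G$ is compact and that
$\mathfrak g$ is not semisimple. Let $\mathfrak a$ be the last non-zero term
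of the derived series of the radical of $\mathfrak g$, and let $U$ be a
uniform open normal subgroup of $G$ \cite{[DDMS]}. Then
$\exp(\mathfrak a \cap \log U)$ is an infinite closed abelian normal subgroup
of $G$. $\square$

\section{Outer actions of semisimple groups over local fields}

Let $k_1, \ldots, k_r$ be non-archimedean local fields, let $\mathbf G_j$ be
a connected semisimple group over $k_j$, and put
$\mathcal G = \prod_j \mathbf G_j(k_j)$. In positive characteristic a compact
open subgroup of $\mathcal G$ need not be finitely generated: this happens
for $PGL_p(\mathbb F_p(\!(t)\!))$. It is for this reason that the case
$D = P'$ was included in Theorem 2.4.

We use the following theorem of C. Riehm (\cite{[Ri]}, see also \cite{[CS]}).
Let $\mathbf H$ be a simply connected, absolutely almost simple group over a
non-archimedean local field $\ell$, and let $V$ be a compact open subgroup of
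$\mathbf H(\ell)$. Then every closed normal subgroup of $V$ is either open or
contained in the finite centre of $\mathbf H(\ell)$. We also use the fact
that open subgroups of $\mathbf H(\ell)$ and of $\mathbf G_j(k_j)$ are
Zariski dense. For this and the other structural facts below, see
\cite{[Ma]}, Chapter I.

\begin{lemm}
Let $P$ be a compact subgroup of $\mathcal G$ with open normalizer. Then $P'$
is finitely generated. If $P$ is solvable, then $P$ is finite.
\end{lemm}

\noindent
\textbf{Proof}. The simply connected covers of the $\mathbf G_j$ give a
proper continuous homomorphism
$$\pi : \prod_i \mathbf H_i(\ell_i) \longrightarrow \mathcal G,$$
where the finitely many $\mathbf H_i$ are simply connected and absolutely
almost simple over local fields $\ell_i$. Since the covers are central, the
image of $\pi$ contains all the commutators of $\mathcal G$. So
$T = \pi^{-1}(P')$ is a compact group with open normalizer, and
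$\pi(T) = P'$. It is enough to show that $T$ is finitely generated.

Choose compact open pro-$p_i$ subgroups $V_i \subset \mathbf H_i(\ell_i)$,
meeting the centres trivially, such that $V = \prod_i V_i$ normalizes $T$.
Let $W_i$ be the projection of $T \cap V$ to $V_i$, and put
$T_i = T \cap V_i$. Both are closed normal subgroups of $V_i$, so each is
trivial or open. If $W_i$ is open, then $T_i \supset [V_i,W_i] \neq \{e\}$,
and $T_i$ is open as well. Hence $\prod_i T_i$ is open in $T$. If $T_i$ is
open, it is not abelian, so $\Phi(T_i) \neq \{e\}$. Riehm's theorem, applied
to $T_i$, shows that $\Phi(T_i)$ is open. Thus every $T_i$ is finitely
generated, and so is $T$.

Assume that $P$ is solvable. The Zariski closure of its projection to
$\mathbf G_j(k_j)$ is solvable and has a Zariski dense normalizer. It is thus
a solvable normal subgroup of a semisimple group, and so it is finite.
$\square$

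\begin{theo}
Assume that $G$ has an open subgroup isomorphic to an open subgroup of
$\mathcal G$. Then every outer action of $G$ on a factor is strictly outer.
\end{theo}

\noindent
\textbf{Proof}. Let $S$ be the support of an outer action. Choose a compact
open subgroup $U$ of $G$ which is identified with a product of open pro-$p_j$
subgroups of the $\mathbf G_j(k_j)$. The group $P = S \cap U$ is closed and
normal in $U$, so $P'$ is finitely generated by Lemma 4.1. By Theorem 2.4 and
outerness, $P'$ is abelian. Thus $P$ is solvable, hence finite. So $S$ is
discrete, and Proposition 1.3 applies. $\square$

\bigskip

For isotropic simple groups, even outerness need not be assumed.

\begin{coro}
Let $\mathbf H$ be a simply connected, absolutely almost simple, isotropic
group over a non-archimedean local field $k$. Let $G$ be the quotient of
$\mathbf H(k)$ by its centre, for instance $G = PSL_n(k)$ with $n \geq 2$.
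Let $\alpha$ be an action of $G$ on a factor $M$.

\noindent
1) Either every $\alpha_g$ is inner, or $\alpha$ is strictly outer.

\noindent
2) If $M$ is a II$_1$ factor with separable predual and $\alpha$ is
non-trivial, then $\alpha$ is strictly outer. In particular $M \rtimes L$ is
a factor for every closed subgroup $L$ of $G$.
\end{coro}

\noindent
\textbf{Proof}. The group $G$ is simple as an abstract group (\cite{[Ma]},
Chapter I), and the elements acting by inner automorphisms form a normal
subgroup. So 1) follows from Theorem 4.2.

For 2), assume that every $\alpha_g$ is inner. The Polish group
$\mathcal U(M)/\T$ embeds continuously in ${\rm Aut}(M)$. By the
Lusin--Souslin theorem, $\alpha$ defines a Borel homomorphism
$\varphi : G \longrightarrow \mathcal U(M)/\T$, which is then continuous
\cite{[K]}. The norm $\| \cdot \|_2$ gives a compatible bi-invariant metric
on $\mathcal U(M)/\T$. Since $\mathbf H$ is isotropic, there exist
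$a,u \in G$ with $u \neq e$ and $a^nua^{-n} \to e$. By bi-invariance,
$\varphi(u) = 1$. Since $G$ is simple, $\alpha$ is trivial. $\square$

\section{Outer actions of just infinite and compact groups}

The results of Section 2 do not require the group to be linear.

\begin{prop}
Assume that $G$ has a finitely generated open pro-$p$ subgroup, and that
every non-trivial closed normal subgroup of $G$ is open and non-abelian. Then
every outer action of $G$ on a factor is strictly outer.
\end{prop}

\noindent
\textbf{Proof}. Let $U$ be a finitely generated open pro-$p$ subgroup, and
let $S$ be the support of an outer action. If $S \neq \{e\}$, then $S \cap U$
is open in $U$, hence finitely generated. By Theorem 2.5, $S$ is abelian,
which is excluded. So $S = \{e\}$, and Proposition 1.3 applies. $\square$

\begin{ex}
{\rm An infinite pro-$p$ group is \emph{just infinite} if all its non-trivial
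closed normal subgroups are open. If such a group is not virtually abelian,
its Frattini subgroup is non-trivial, hence open, and Proposition 5.1
applies. This covers the Nottingham group and the pro-$2$ completion of the
first Grigorchuk group. The proposition also applies to every non-abelian
topologically simple group with a finitely generated open pro-$p$ subgroup.}
\end{ex}

An action of a compact group $G$ on a factor $M$ is \emph{minimal} if it is
faithful and $(M^G)' \cap M = \C$. This is equivalent to strict outerness
\cite{[V1]}. Every second countable compact group has a minimal action on $R$
(see \cite{[V2]}), and any two such actions are conjugate \cite{[MT]}. With
Corollary 3.3, Theorem 4.2 and Example 5.2, this gives the following result.

\begin{coro}
Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra, a
compact open subgroup of a semisimple group over a non-archimedean local
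field, or a just infinite pro-$p$ group which is not virtually abelian. Then
every outer action of $G$ on a factor is minimal, and $G$ has exactly one
outer action on $R$ up to conjugacy.
\end{coro}

\begin{rem}
{\rm We do not obtain a criterion for all totally disconnected groups. Lemma
2.1 uses the chain of normal subgroups of prime index, and Lemma 2.3 uses
finite generation. The full automorphism group of a regular tree of degree at
least $3$, for instance, is not covered by our results.}
\end{rem}

\end{document}
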